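\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\tr}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title[Prescribing the spectrum of transfer operators]
{Prescribing the spectrum of transfer operators for expanding circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all sequences that occur as the eigenvalues of the transfer
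operator of an analytic expanding circle map, by showing that four classical
necessary conditions are also sufficient. The maps are obtained from positive
kernels, with the help of an auxiliary geometric sequence of eigenvalues which
a rank one perturbation moves to the prescribed positions.
\end{abstract}

\maketitle

\section{Introduction}
Much of the statistical behaviour of a chaotic map is encoded in the eigenvalues
of its transfer operator, which are the rates appearing in the asymptotic
expansion of correlation functions (see, for example, \cite{Bal}). These
eigenvalues can rarely be computed, and so it is natural to ask which
configurations are possible at all. The aim of this article is to answer this
question for analytic expanding maps of the unit circle $\T$.

The transfer operator of such a map $\tau$,
\begin{equation}\label{eq:L}
 (\tr f)(w)=\sum_{\tau(z)=w}\frac{f(z)}{|\tau'(z)|}\qquad(w\in\T),
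\end{equation}
is compact on suitable spaces of holomorphic functions \cite{Rue}. Keller and
Rugh \cite{KR} gave an example with an eigenvalue outside the essential spectral
radius on $C^1$. Non-trivial spectra were computed in full by Slipantschuk,
Bandtlow and Just \cite{SBJ} for one family of maps, and then by Bandtlow, Just
and Slipantschuk \cite{BJS} for all expanding finite Blaschke products. The main
theorem of \cite{BJS} states that the eigenvalues are in this case
\begin{equation}\label{eq:blaschke}
 1,\ \lambda,\ \overline{\lambda},\ \lambda^2,\ \overline{\lambda}{}^2,\ \ldots,
\end{equation}
where $\lambda$ is the multiplier of the fixed point in the unit disk. Bandtlow
and Naud \cite{BN} treated reciprocals of Blaschke products, and deduced almost
exponential lower bounds, along a subsequence of the eigenvalues, for a dense set
of analytic maps. In the smooth category, J\'ez\'equel has realised a large class
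of entire functions as determinants of weighted hyperbolic systems \cite{Jez20}.
More recently he has shown how to deform finitely many eigenvalues and
eigenfunctions of a generic expanding map, and has exhibited simple real
eigenvalues other than $1$ \cite{Jez26}. None of these results allows the whole
spectrum of \eqref{eq:L} to be chosen freely. To our knowledge, it was not even
known whether the spectrum can be finite without being $\{0,1\}$.

Our main result (Theorem~\ref{thm:main}) replaces the family
\eqref{eq:blaschke} by the complete list of spectra. A sequence
$(\lambda_i)_{i\ge0}$, ordered by non-increasing modulus and padded with zeros if
necessary, is the eigenvalue sequence of an analytic expanding circle map if and
only if it is invariant under complex conjugation, decays at least exponentially,
and satisfies
\[
 \lambda_0=1>|\lambda_1|,\qquad \sum_{i\ge0}\lambda_i^{\,l}>0\quad\text{for all }l\ge1 .
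\]
Each such sequence occurs, with the given multiplicities and with no other
non-zero eigenvalues, in every sufficiently large degree and for both
orientations. No single degree suffices for all sequences
(Example~\ref{ex:degree}).

This is an analogue of the theorem of Boyle and Handelman \cite{BH} on
non-negative matrices, which we use to handle finitely many eigenvalues. The
difficulty lies in the remaining ones. A map of large degree can imitate a
positive kernel, but the error has infinite rank and creates unwanted
eigenvalues. We therefore build into the map a composition operator, of the kind
responsible for \eqref{eq:blaschke} in \cite{BJS}, whose geometric sequence of
eigenvalues dominates the error. A critical point of its symbol ensures that all
these eigenvalues can be moved, in a stable way, by changing one column of the
matrix of $\tr$. The required column is found by a partial fraction expansion.
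This device is familiar from the theory of rank one perturbations, where Baranov
and Yakubovich \cite{BY} use it to remove the spectrum of a compact selfadjoint
operator. A fixed point argument then makes the construction exact.

The article is structured as follows. Section~\ref{sec:spaces} introduces the
function spaces, and Section~\ref{sec:circle} recalls why the four conditions are
necessary. In Section~\ref{sec:model} we study the composition operator and its
perturbations, and in Section~\ref{sec:rankone} we move its eigenvalues.
Section~\ref{sec:kernels} associates circle maps with positive kernels. These
ingredients are combined in Section~\ref{sec:main}, which contains the main
theorem and some examples.

\section{Function spaces}\label{sec:spaces}
We write $\D$ for the open unit disk, $\T_t=\{|z|=t\}$, and
$A_t=\{t<|z|<1/t\}$ for $0<t<1$. Normalised arc length on any of the circles
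$\T_t$ is denoted by $\nu$, and $[z^k]F$ is the $k$-th Laurent coefficient of
$F$. Powers are written $F^j$ and iterates $F^{\circ j}$. The operator
$b\otimes\ell$ maps $f$ to $\ell(f)b$. Eigenvalues are always counted with
algebraic multiplicity.

\begin{defn}
The Hardy--Hilbert space $H^2(A_t)$ consists of the Laurent series
$\sum a_kz^k$ with $\sum|a_k|^2t^{-2|k|}<\infty$. We identify a sequence
$f=(f_j)_{j\ge1}$ with the series $f(z)=\sum_{j\ge1}f_jz^{-j}$, and put
\[
 H^2_t=\Big\{f:\sum_j|f_j|^2t^{-2j}<\infty\Big\},\qquad
 H^\infty_t=\Big\{f:\sup_{|z|>t}|f(z)|<\infty\Big\},
\]
with the obvious norms. We set $e_k(z)=z^{-k}$ and $e_k^*(f)=f_k$.
\end{defn}

There are continuous inclusions $H^2_t\subset H^\infty_{t'}\subset H^2_{t'}$ for
$t<t'$. Taking the principal part is a bounded map from the bounded holomorphic
functions on $A_t$ to $H^\infty_t$.

The maps $(\iota_\pm f)(z)=f(z)\pm f(1/z)$ identify $H^2_t$ with the even and the
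odd functions of mean zero in $H^2(A_t)$, parity being understood with respect to
$z\mapsto1/z$. If an operator $\K$ preserves mean values and parity, we define
operators $\K^\pm$ on sequences by $\iota_\pm\K^\pm=\K\iota_\pm$. If $\K$ is
compact, its non-zero eigenvalues are $1$ together with those of $\K^+$ and
$\K^-$.

\begin{lem}\label{lem:compare}
Let $M_1,M_2$ be compact operators on Banach spaces, and suppose that
$M_2\U=\U M_1$ for a bounded operator $\U$ with dense range. Then the multiplicity
of any $\zeta\ne0$ as an eigenvalue of $M_2$ is at most its multiplicity for
$M_1$, with equality if $\U$ is injective.
\end{lem}

\begin{proof}
The Riesz projections at $\zeta$ satisfy $\Pi_2\U=\U\Pi_1$. As $\Pi_2$ has finite
rank and $\U$ has dense range, $\U$ maps the range of $\Pi_1$ onto that of $\Pi_2$.
\end{proof}

\section{Circle maps and transfer operators}\label{sec:circle}
An \emph{analytic expanding circle map} is a real analytic map
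$\tau\colon\T\to\T$ with $|\tau'|>1$. Its transfer operator \eqref{eq:L} satisfies
\begin{equation}\label{eq:dual}
 \int_\T(\tr f)\,h\,d\nu=\int_\T f\,(h\circ\tau)\,d\nu .
\end{equation}
Multiplication by $z$ conjugates $\tr$ to the operator
$f\mapsto\pm\sum_k\phi_k'\cdot f\circ\phi_k$ of \cite{BJS,BN}, where the $\phi_k$
are the inverse branches and the sign is the orientation of $\tau$. Thus $\tr$ is
trace class on $H^2(A_t)$ for all $t$ close to $1$ (see \cite[Section~2]{BN}). By
Lemma~\ref{lem:compare}, its non-zero eigenvalues are the same on every space
$H^2(A_t)$ on which it acts compactly. Ordered by non-increasing modulus, and
followed by zeros if they are finite in number, they form the \emph{eigenvalue
sequence} of $\tau$. The order of terms of equal modulus is disregarded.

\begin{defn}
A complex sequence $\Lambda=(\lambda_i)_{i\ge0}$ of non-increasing modulus is
\emph{admissible} if
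\begin{enumerate}[(i)]
\item $\lambda_0=1>|\lambda_1|$;
\item $\Lambda$ is invariant under complex conjugation;
\item $|\lambda_i|\le Cq^i$ for all $i$, for some $C>0$ and $0<q<1$;
\item $\sum_{i\ge0}\lambda_i^{\,l}>0$ for every integer $l\ge1$.
\end{enumerate}
\end{defn}

The following facts are well known.

\begin{prop}\label{prop:nec}
The eigenvalue sequence of an analytic expanding circle map is admissible.
\end{prop}

\begin{proof}
Condition (i) is the Ruelle--Perron--Frobenius theorem \cite[Chapter~2]{Bal}, and
(ii) holds because $\tr$ preserves real functions. For (iii) see
\cite[Theorem~1.1]{BN}. Finally, the trace formula (see \cite{Rue} or
\cite[Section~2]{BN}) gives
\begin{equation}\label{eq:trace}
 \sum_{i\ge0}\lambda_i^{\,l}
 =\sum_{z\in\T,\ \tau^{\circ l}(z)=z}\frac1{|1-(\tau^{\circ l})'(z)|}\,.
\end{equation}
If $\tau$ has degree $n$, the sum on the right has $|n^l-1|\ge1$ terms, whence (iv).
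\end{proof}

\section{A model operator}\label{sec:model}
In this section we construct a composition operator with eigenvalues $\rho^k$ and
show that one fixed coordinate controls the size of all its eigenvectors, even
after perturbation. Fix $\rho\in[3/4,1)$. For $c\in(3/4,1)$ put
\[
 \kappa(z)=1-(1-z/c)^2,\qquad\psi(u)=c\big(1-\sqrt{1-u}\big),\qquad
 \varphi(z)=\psi(\rho\kappa(z)),
\]
with the principal square root. Then $\kappa\circ\psi$ is the identity, and
$\varphi(\psi(u))=\psi(\rho u)$.

\begin{lem}
If $c$ is close enough to $1$, then $\varphi$ is holomorphic near $\cD$, satisfies
$|\varphi|<c$ on $\cD$, and has a simple zero at $0$ as its only zero in $\cD$.
\end{lem}

\begin{proof}
The roots of $1-\rho x(2-x)$ have modulus $\rho^{-1/2}$, so
$y=1-\sqrt{1-\rho x(2-x)}$ continues holomorphically from $x=0$ to
$|x|<\rho^{-1/2}$. Fix $0<|x|<1$ and let $\rho$ vary. We have $y=x$ at $\rho=1$,
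and $y(2-y)=\rho x(2-x)$ gives
\[
 \rho\,\partial_\rho\log|y|=\tfrac12+\tfrac12\operatorname{Re}\frac1{1-y}\ge\tfrac34
 \qquad\text{as long as }|y|<1 .
\]
Hence $|y|\le\rho^{3/4}$ on $\cD$, and so $|y|<1$ for $|x|\le1/c$ if $c$ is close
to $1$. In particular the root is the principal one there, and
$\varphi(z)=c\,y(z/c)$. Finally, $\kappa\circ\varphi=\rho\kappa$, and the zeros of
$\kappa$ are $0$ and $2c$.
\end{proof}

We fix such a $c$, depending only on $\rho$, as well as radii
\[
 c<c_1<c_2<s<R<1 ,
\]
and write $\mathcal N=\{1/100<|z|<c_1\}$. Since $\psi(u)=cu/(1+\sqrt{1-u})$,
\begin{equation}\label{eq:psibound}
 0.3\,|u|\le|\psi(u)|\le c|u|\qquad(|u|\le1).
\end{equation}
By Lagrange inversion,
\begin{equation}\label{eq:lagrange}
 [u^k]\psi^j=c^j\,2^{j-2k}\,\frac jk\binom{2k-j-1}{k-1}\qquad(1\le j\le k),
\end{equation}
which for fixed $j$ is positive and asymptotic to a positive multiple of
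$k^{-3/2}$. A matching upper bound follows from the classical method of
singularity analysis \cite[Chapter~VI]{FS}.

\begin{lem}\label{lem:darboux}
There is a constant $C$ such that, for every bounded holomorphic $g$ on
$\mathcal N$ and every $k\ge1$,
\[
 \Big|\int_\T g(\psi(u))\,u^{-k}\,d\nu(u)\Big|\le Ck^{-3/2}\sup_{\mathcal N}|g| .
\]
\end{lem}

\begin{proof}
For a small fixed $\delta>0$, deform $\T$ into $\T_{1+\delta}$ together with both
sides of the slit $[1,1+\delta]$. The circle contributes
$O((1+\delta)^{-k})\sup|g|$. Across the slit, $g\circ\psi$ jumps by
$g(c+ic\sqrt{u-1})-g(c-ic\sqrt{u-1})=O(\sqrt{u-1})\sup|g|$, and
$\int_1^{1+\delta}\sqrt{u-1}\,u^{-k-1}du=O(k^{-3/2})$.
\end{proof}

The perturbations of $\varphi$ that we meet will not be defined near its fixed
point. Let $\mathcal T_\eps$ be the set of functions $T$, holomorphic near the
annulus $\{\eps\le|z|\le R\}$, which satisfy $T(\bar z)=\overline{T(z)}$ and
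$|T-\varphi|\le\eps$ on it. In this section $o(1)$ refers to $\eps\to0$ and is
uniform in all choices. The next lemma is a substitute for Koenigs linearisation.

\begin{lem}\label{lem:lin}
If $\eps$ is small, then for each $T\in\mathcal T_\eps$ there are a real number
$\omega=\rho+o(1)$ and a holomorphic function $\gamma(z)=z+o(1)$ on $\mathcal N$
such that $\Psi=\gamma\circ\psi$ satisfies
\[
 T(\Psi(u))=\Psi(\omega u)\qquad(u\in\T).
\]
\end{lem}

\begin{proof}
Let $\mathcal R=\{1/200\le|z|\le s\}$. Choose an integer $N\geq1$ and $a>0$ such
that $\rho^N\kappa$ maps $\mathcal R$ into $\mathcal C=\{a<|u|<1/4\}$. On compact
subsets of $\D\setminus\{0\}$, the map $S=\kappa\circ T\circ\psi$ has the form
$S(u)=\rho ue^{v(u)}$ with $v=o(1)$. It has an inverse $S^{-1}(u)=u/\rho+o(1)$ on
$\{a/2<|u|<1/2\}$.

Split functions in the Hardy--Hilbert space of $\mathcal C$ as $h=h_-+h_0+h_+$
according to the sign of the exponent, and consider
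\[
 h\mapsto h_+-h_+\circ S+h_-\circ S^{-1}-h_-+h_0 .
\]
The sets $S(\mathcal C)$ and $S^{-1}(\mathcal C)$ stay in fixed compact subsets of
$\{|u|<1/4\}$ and $\{|u|>a\}$, respectively. Hence this operator is within $o(1)$
in norm of the invertible diagonal operator with entries $1$ and $\pm(1-\rho^k)$,
$k\ge1$. So it maps some $h=o(1)$ with real coefficients to $v$. Then
\[
 \tilde\kappa(u)=u\exp\big(h_+(u)+h_-(S^{-1}(u))\big)
\]
satisfies $\tilde\kappa\circ S=\omega\tilde\kappa$ on $\mathcal C$, with
$\omega=\rho e^{h_0}$.

On $\mathcal R$, the function $\kappa_T=\tilde\kappa\circ\kappa\circ T^{\circ N}$
equals $\rho^N\kappa+o(1)$, and $\kappa_T(T(z))=\omega\kappa_T(z)$ whenever $z$
and $T(z)$ lie in $\mathcal R$. It has a simple critical point $c_T=c+o(1)$.
Divide $\kappa_T$ by its value at $c_T$. Then $\kappa_T=\kappa+o(1)$, and
$(1-\kappa_T(z))/(1-z/c_T)^2$ is holomorphic and equal to $1+o(1)$, by the maximum
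principle near $c$. Taking its square root, we can write
$\kappa_T=\kappa\circ\chi$ with $\chi(z)=z+o(1)$. Let $\gamma=\chi^{-1}$ on
$\mathcal N$, so that $\kappa_T(\Psi(u))=u$.

For $u\in\T$, the points $T(\Psi(u))$ and $\Psi(\omega u)$ both equal
$\psi(\rho u)+o(1)$, and both have image $\omega u$ under $\kappa_T$. They
coincide, since $\kappa'\ne0$ on $\psi(\T_\rho)$.
\end{proof}

Now fix $m\ge1$. Let $Q$ be the projection which sets the coordinates
$f_1,\dots,f_m$ to zero, and let $Y=QH^2_s$. For $\eps\le1/40$ we denote by
$\M_\eps$ the set of real matrices of the form
\[
 M_{jk}=[z^k]T^j+E_{jk}\quad(j,k>m),\qquad T\in\mathcal T_\eps,\quad
 |E_{jk}|\le\eps\,20^{-j}R^{-k},
\]
and we write $M_T$ when $E=0$. For small $\eps$ we have
$|M_{jk}|\le2c^jR^{-k}$, so $M$ is a trace class operator on $Y$. Moreover,
$T\mapsto M_T$ is continuous from the supremum norm on $\T_R$ to the operator norm.

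\begin{prop}\label{prop:stable}
There are $\eps\in(0,1/40]$ and $C>0$, depending on $\rho$ and $m$, such that every
$M\in\M_\eps$ has the following properties.
\begin{enumerate}[(a)]
\item The non-zero eigenvalues of $M$ on $Y$ are real and simple. They can be
listed as $\rho^m\alpha_i$, $i\ge1$, where, for some
$\omega\in[\rho^{3/2},\rho^{1/2}]$,
\begin{equation}\label{eq:alpha}
 \omega^{i+1/4}\le\alpha_i\le\omega^{i-1/4}\qquad(i\ge1).
\end{equation}
\item There are corresponding real eigenvectors $f^{(i)}$ with
$e_{m+1}^*(f^{(i)})=1$ and $\|f^{(i)}\|_Y\le C$.
\end{enumerate}
\end{prop}

\begin{proof}
Constants $C$ may depend on $\rho$ and $m$, but not on $\eps$ or $M$. Take
$\omega,\gamma,\Psi$ from Lemma~\ref{lem:lin}, with $\eps$ so small that
$|\gamma|\le c_2$ and $\omega>0.6$. By \eqref{eq:psibound}, $\Psi$ is holomorphic
for $1/20\le|u|<1$ and continuous up to $\T$. Put $U_{jk}=[u^k]\Psi^j$ for $j>m$
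and $k\in\mathbb Z$. Applying Lemma~\ref{lem:darboux} to $\gamma^j$ and to
$\gamma^{m+1}-z^{m+1}$, and using \eqref{eq:lagrange}, we obtain
\begin{equation}\label{eq:U}
 |U_{jk}|\le Cc_2^jk^{-3/2},\qquad|U_{m+1,k}|\ge C^{-1}k^{-3/2}\qquad(j,k>m).
\end{equation}
Let $\ell^1$ be indexed by $k>m$. Define $\mathcal D$ on $\ell^1$ and
$\U\colon\ell^1\to Y$ by
\[
 (\mathcal Dx)_k=\omega^kx_k,\qquad(\U x)_j=\sum_{k>m}\frac{U_{jk}}{U_{m+1,k}}\,x_k .
\]
Then $\|\U\|\le C$ and $e_{m+1}^*(\U x)=\sum_kx_k$. We shall also use the space
$Z\subset Y$ with norm $\|f\|_Z=\sum_{j>m}10^j|f_j|$.

\emph{Step 1: $\U$ almost intertwines $\mathcal D$ and $M$.}
Let $g_j(z)=\sum_{i\le m}([z^i]T^j)z^i$. As $|T|\le2\eps$ on $\T_\eps$, we have
$|g_j(z)|\le2(2\eps)^j\eps^{-m}$ for $2\eps\le|z|\le1$. By Lemma~\ref{lem:lin},
\[
 \sum_{i>m}([z^i]T^j)U_{ik}=\int_\T(T^j-g_j)(\Psi(u))\,u^{-k}d\nu
 =\omega^kU_{jk}-\int_\T g_j(\Psi(u))\,u^{-k}d\nu .
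\]
By Lemma~\ref{lem:darboux}, \eqref{eq:U} and the bound on $E$, the $(j,k)$ entry of
$\mathcal S=M\U-\U\mathcal D$ is therefore at most
$C(2\eps)^j\eps^{-m}+C\eps\,20^{-j}$ in modulus. Since $j>m$, this gives
$\|\mathcal S\|_{\ell^1\to Z}\le C\eps$.

\emph{Step 2: $\U$ has a right inverse on $Z$.}
The curve $\Psi(\T_{1/2})$ winds once around $0$ within $\{|z|>1/8\}$. For $f\in Z$
we can therefore expand
\[
 f(\Psi(u))\frac{u\Psi'(u)}{\Psi(u)}=\sum_{k\in\mathbb Z}a_ku^{-k}\quad(u\in\T_{1/2}),
 \qquad|a_k|\le C2^{-k}\|f\|_Z ,
\]
and Cauchy's formula along this curve gives $f_j=\sum_{k\in\mathbb Z}a_kU_{jk}$.
Put $\V f=(a_kU_{m+1,k})_{k>m}$. Then $\|\mathcal D^{-1}\V\|_{Z\to\ell^1}\le C$, and
\[
 (f-\U\V f)_j=\sum_{k\le m}a_kU_{jk}.
\]
For $k\le m<j$ we have $U_{jk}=[u^k](\Psi^j-\psi^j)$. Integrating over $\T_{1/20}$,
where $|\Psi|,|\psi|\le1/15$, we find $|U_{jk}|\le o(1)\,j\,15^{-j}20^k$. Hence
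$\|I-\U\V\|_{Z\to Z}=o(1)$, and $\mathcal W=\V(\U\V)^{-1}$ satisfies
$\U\mathcal W=I$ on $Z$. In particular, $\U$ has dense range. Together with Step~1
we get
\begin{equation}\label{eq:intertwine}
 M\U=\U\mathcal D(I+\mathcal E),\qquad
 \mathcal E=\mathcal D^{-1}\mathcal W\mathcal S,\qquad
 \|\mathcal E\|_{\ell^1\to\ell^1}\le C\eps .
\end{equation}

\emph{Step 3: eigenvalues and eigenvectors.}
Fix $\delta>0$ with $1-\delta>\rho^{1/8}$, and take $\eps$ so small that
$\|\mathcal E\|\le\delta/4$ and $\rho^{3/2}\le\omega\le\rho^{1/2}$. The disks
$\Delta_k=\{|\zeta-\omega^k|<\delta\omega^k\}$, $k>m$, have disjoint closures. For
$\zeta\ne0$ outside these disks,
$\|(\zeta-\mathcal D)^{-1}\mathcal D\|\le1/\delta$, so
$\zeta-\mathcal D(I+t\mathcal E)$ is invertible for $0\le t\le1$. By continuity of
the Riesz projections in $t$, the compact operator $\mathcal D(I+\mathcal E)$ has
exactly one eigenvalue $\zeta_k$ in each $\Delta_k$, and no other non-zero
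eigenvalue.

If $x$ is an eigenvector for $\zeta_k$, then for $j\ne k$
\[
 |x_j|=\frac{\omega^j}{|\zeta_k-\omega^j|}\,|(\mathcal Ex)_j|
 \le\delta^{-1}|(\mathcal Ex)_j| .
\]
Thus $\sum_{j\ne k}|x_j|\le\|x\|/4$, and so $|\sum_jx_j|\ge\|x\|/2$. Normalising
$\sum_jx_j=1$, we obtain an eigenvector $\U x$ of $M$ with $e_{m+1}^*(\U x)=1$ and
$\|\U x\|_Y\le2\|\U\|$. By \eqref{eq:intertwine} and Lemma~\ref{lem:compare}, the
$\zeta_k$ are simple eigenvalues of $M$ and exhaust its non-zero spectrum. They are
real, as are the normalised eigenvectors, because $M$ and $\omega$ are real.
Finally, $\alpha_i=\rho^{-m}\zeta_{m+i}$ satisfies \eqref{eq:alpha} once
$(\omega/\rho)^m$ is close enough to $1$.
\end{proof}

\section{Rank one perturbations}\label{sec:rankone}
We now move the eigenvalues of $M\in\M_\eps$ by changing its first column. A
\emph{target} is a conjugation-invariant sequence $\mu=(\mu_i)_{i\ge1}$ with
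$|\mu_i|\le\rho^{3i}$; zero terms are allowed. For any summable sequence $\mu$ we
write $d_\mu(\zeta)=\prod_i(1-\mu_i\zeta)$.

\begin{lem}\label{lem:ML}
Let $\mu$ be a target, and let $\alpha$ satisfy \eqref{eq:alpha} with
$\omega\in[\rho^{3/2},\rho^{1/2}]$. Then
\[
 \frac{d_\mu(\zeta)}{d_\alpha(\zeta)}=1-\zeta\sum_{i\ge1}\frac{\beta_i}{1-\alpha_i\zeta},
 \qquad\text{where}\quad
 \beta_i=\frac{-\alpha_i\,d_\mu(1/\alpha_i)}{\prod_{l\ne i}(1-\alpha_l/\alpha_i)} .
\]
The $\beta_i$ are real, and $|\beta_i|\le C\rho^{i^2/10}$ with $C$ depending only on
$\rho$.
\end{lem}

\begin{proof}
Let $|\zeta|=\omega^{-i-1/2}$ with $i\ge0$. Since $\rho^3\le\omega^2$,
\[
 |d_\mu(\zeta)|\le\prod_{l\ge1}(1+\omega^{2l-i-1/2})\le C\omega^{-(i+1/2)^2/4}.
\]
On the other hand, by \eqref{eq:alpha},
\[
 |d_\alpha(\zeta)|\ge\prod_{l\le i}(\omega^{l-i-1/4}-1)\prod_{l>i}(1-\omega^{l-i-3/4})
 \ge C^{-1}\omega^{-i(i-1)/2}.
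\]
So $F=d_\mu/d_\alpha$ is at most $C\omega^{(i^2-3i)/4}$ in modulus on this circle.
The only possible pole of $F$ between the circles with indices $i-1$ and $i$ is
$1/\alpha_i$, with residue $\beta_i/\alpha_i^2$. As $\omega\le\rho^{1/2}$, the bound
on $\beta_i$ follows. Since $F$ tends to $0$ on the circles, Cauchy's formula shows
that $F$ is the sum of its principal parts,
$F(\zeta)=-\sum_i\beta_i\alpha_i^{-1}(1-\alpha_i\zeta)^{-1}$. It remains to subtract
the identity $F(0)=1$.
\end{proof}

With $\eps$, $\alpha_i$ and $f^{(i)}$ as in Proposition~\ref{prop:stable}, we define
for $M\in\M_\eps$ and $J\ge0$ the real vectors
\[
 b_J(M)=\rho^m\sum_{i\ge1}\beta_i(\rho^m\alpha_i)^{-J}f^{(i)},\qquad b(M)=b_0(M).
\]

\begin{prop}\label{prop:place}
For every target $\mu$ the following hold.
\begin{enumerate}[(a)]
\item The non-zero eigenvalues of $M+b(M)\otimes e_{m+1}^*$ on $Y$ are the non-zero
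terms of $(\rho^m\mu_i)_{i\ge1}$.
\item Each map $b_J\colon\M_\eps\to Y$ is bounded, and continuous with respect to
the operator norm, and $b(M)=M^Jb_J(M)$.
\item $\sum_j|b(M_\varphi)_j|\le C\rho^m$, where $C$ depends only on $\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Put $\xi=\rho^m\zeta$. By Lidskii's theorem, the formula for the determinant of
a rank one perturbation, and Lemma~\ref{lem:ML},
\[
 \det\big(I-\zeta M-\zeta\,b(M)\otimes e_{m+1}^*\big)
 =d_\alpha(\xi)\Big(1-\xi\sum_i\frac{\beta_i}{1-\alpha_i\xi}\Big)=d_\mu(\xi).
\]

(b) Simple eigenvalues and their normalised eigenvectors depend continuously on
$M$. So do the $\beta_i$, because the products defining them converge uniformly by
\eqref{eq:alpha}. The series for $b_J$ converges absolutely and uniformly on
$\M_\eps$ by Lemma~\ref{lem:ML} and Proposition~\ref{prop:stable}.

(c) The matrix $M_\varphi$ is triangular with diagonal $(\rho^k)_{k>m}$. Since
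$\varphi(\psi(u))=\psi(\rho u)$, its eigenvectors are
$f^{(i)}_j=[u^k]\psi^j/[u^k]\psi^{m+1}$ with $k=m+i$. By \eqref{eq:lagrange}, the
numbers $c^{-j}j^{-1}[u^k]\psi^j$ are non-increasing in $j$, the ratio of
consecutive ones being $2(k-j)/(2k-j-1)$. Therefore
$0\le f^{(i)}_j\le(j-m)c^{j-m-1}$, and $\sum_jf^{(i)}_j\le(1-c)^{-2}$ for all $i$
and $m$.
\end{proof}

\section{Circle maps from positive kernels}\label{sec:kernels}
Next we construct expanding maps whose transfer operators are close to a given
integral operator, and describe the error. Let $\eps\le1/40$. Let $p$ be a real
polynomial with $p(0)=0$ and $|p|<c$ on $\cD$, and let $r>0$ satisfy
\begin{equation}\label{eq:r}
 |p(z)|\ge4r\qquad(\eps\le|z|\le1).
\end{equation}
By the Schwarz lemma, $|p(z)|\le\vartheta|z|$ on $\cD$ for some $\vartheta<c$. In
particular $4r\le\eps$. We consider kernels
\begin{equation}\label{eq:G}
 G(z,w)=\frac w{w-p(z)}+\frac{p(1/z)w}{1-p(1/z)w}+g(z,w)
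\end{equation}
which are positive on $\T^2$. Here $g$ is bounded and holomorphic on
$A_{r/2}\times A_r$, has mean zero in $w$, and satisfies $g(1/z,1/w)=g(z,w)$. The
operator
\[
 (\K f)(w)=\int_\T G(z,w)f(z)\,d\nu(z)
\]
preserves mean values and parity. In this section, constants and the meaning of
``$n$ large'' depend only on $\rho$, $\eps$, $p$, $r$, an upper bound for $|g|$, and
a positive lower bound for $G$ on $\T^2$.

Let $H$ be the solution of $w\partial_wH=g$ with mean zero in $w$. It is bounded on
$A_{r/2}\times A_r$ and imaginary on $\T^2$. The function
\[
 \Theta(z,w)=\frac{w-p(z)}{1-p(1/z)w}\,e^{H(z,w)}
\]
has modulus $1$ on $\T^2$, with winding number $0$ in $z$ and $1$ in $w$, and
\[
 w\partial_w\Theta=G\Theta,\qquad\Theta(1/z,1/w)=1/\Theta(z,w).
\]
Thus $\Theta(z,\cdot)$ is a diffeomorphism of $\T$ with Jacobian $G(z,\cdot)$, and
\begin{equation}\label{eq:tau}
 \Theta(z,\tau(z))=z^n
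\end{equation}
defines an analytic circle map $\tau$ of degree $n$ with $\tau(1/z)=1/\tau(z)$.
Differentiation gives $G(z,\tau(z))|\tau'(z)|=n+O(1)$, so $\tau$ is expanding for
large $n$. Let $\tr$ be its transfer operator.

\begin{prop}\label{prop:error}
For large $n$, the operator $\tr$ is compact on $H^2(A_s)$, the operators $\tr^\pm$
have real matrices, and the following hold.
\begin{enumerate}[(a)]
\item If $r\le t\le R$ and $t'=\max(r,ct)$, then
$\|\tr^\pm-\K^\pm\|_{H^\infty_t\to H^\infty_{t'}}\le CR^n$.
\item There is a function $T$, holomorphic near $\{\eps\le|z|\le R\}$, with
$T(\bar z)=\overline{T(z)}$ and $|T-p|\le CR^n$ on this annulus, such that for
$j,k\ge1$
\[
 \big|(\tr^\pm-\K^\pm)_{jk}-[z^k](T^j-p^j)\big|\le CR^n\,20^{-j}R^{-k}.
\]
\item For fixed $n$, the operators $\tr^\pm-\K^\pm$ on $H^2_s$ depend norm
continuously on $g$, for the topology of locally uniform convergence.
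\end{enumerate}
\end{prop}

\begin{proof}
The matrices are real because $\tr$ preserves real functions and parity. Let $h$ be
a trigonometric polynomial. Expanding $h\circ\Theta(z,\cdot)^{-1}$ in a Fourier
series and evaluating at $z^n$, we obtain, uniformly for $z\in\T$,
\[
 h(\tau(z))=\sum_{l\in\mathbb Z}\int_\T h(w)\,G(z,w)
 \Big(\frac{z^n}{\Theta(z,w)}\Big)^{l}d\nu(w).
\]
Insert this into \eqref{eq:dual}, with $f$ holomorphic on $A_t$ and $r\le t\le R$.
The term $l=0$ gives $\K$. For $l\ge1$ we have
$G\,(z^n/\Theta)^l=-l^{-1}w\partial_w(z^n/\Theta)^l$, where
\[
 \frac{z^n}{\Theta(z,w)}=z^n\,\frac{1-p(1/z)w}{w-p(z)}\,e^{-H(z,w)}
\]
is holomorphic for $r\le|z|\le1$ when $w\in\T$. We may therefore move the
$z$-contour to $\T_{t_1}$, with $t_1$ slightly larger than $t$. There
$z^n/\Theta=O(t_1^n)$, and the series over $l\ge1$ can be summed. The terms
$l\le-1$ reduce to these by the symmetry of $\Theta$. The result is
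\begin{equation}\label{eq:error}
 ((\tr-\K)f)(w)=\int_{\T_{t_1}}\big(f(z)\Phi(z,w)+f(1/z)\Phi(z,1/w)\big)\,d\nu(z)
\end{equation}
for $w\in\T$, where $\Phi=w\partial_w\log(1-z^n/\Theta)$.

For $z\in\T_{t_1}$ and $w\in A_{t'}$ we have
$|w-p(z)|\ge ct-\vartheta t_1\geq C^{-1}$. Hence $\Phi(z,\cdot)$ is holomorphic on
$A_{t'}$ and bounded there by $Ct_1^n$. Letting $t_1$ decrease to $t$ proves (a).
The case $t=R$ shows that $\tr-\K$ is bounded from $H^2(A_s)$ to $H^2(A_c)$. The
same is true of $\K$, so $\tr$ is compact on $H^2(A_s)$. This case also proves (c),
since $\Phi$ depends continuously on $g$, uniformly on
$\T_{t_1}\times\overline{A_c}$.

For (b), let $\eps\le|z|\le R$. By \eqref{eq:r} and Rouch\'e's theorem,
\[
 w\mapsto w-p(z)-z^n(1-p(1/z)w)e^{-H(z,w)}
\]
has exactly one zero $T(z)$ in $\{2r\le|w|\le1\}$. It is simple and satisfies
$|T(z)-p(z)|\le CR^n$, and $T$ is holomorphic and commutes with conjugation. Since
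$1-z^n/\Theta$ is the displayed function divided by $w-p(z)$, the residue theorem
gives
\[
 \int_\T w^j\Phi(z,w)\,d\nu(w)=T(z)^j-p(z)^j+O(R^n(2r)^j).
\]
Moving the contour to $\T_{2r}$ in $\int_\T w^j\Phi(z,1/w)\,d\nu(w)$ crosses no
poles, so this integral is $O(R^n(2r)^j)$. Now apply \eqref{eq:error} to
$f=\iota_\pm e_k$, for which we may take $t_1=R$:
\[
 (\tr^\pm-\K^\pm)_{jk}=[z^k](T^j-p^j)\pm[z^{-k}](T^j-p^j)+O(R^n(2r)^jR^{-k}).
\]
Estimated on $\T_\eps$, where $|T|,|p|\le\eps$, the second term is
$O(R^nj\eps^{j-1+k})$. Since $2r\le\eps\le1/40$, assertion (b) follows.
\end{proof}

\section{Prescribing the spectrum}\label{sec:main}
It remains to deal with the leading eigenvalues and to assemble the pieces. We use
the following case of the Spectral Theorem of Boyle and Handelman \cite{BH}; see
\cite{Laf} for a constructive proof.

\begin{theorem}[Boyle--Handelman]\label{thm:BH}
Let $(\xi_0,\dots,\xi_I)$ be a conjugation-invariant list of non-zero complex
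numbers with $\xi_0>|\xi_i|$ for $i\ge1$ and $\sum_i\xi_i^{\,l}>0$ for all $l\ge1$.
Then it is the list of non-zero eigenvalues of a primitive non-negative real matrix.
\end{theorem}

The point of the next lemma is that the lower bound $\delta_0$ does not depend on
$m$.

\begin{lem}\label{lem:head}
Let $\Lambda$ be admissible. There are $\rho\in[3/4,1)$ and $\delta_0>0$ such that,
for arbitrarily large $m$, we can find a target $\mu$ and a real trigonometric
polynomial $G_m(z,w)$, even and of degree at most $m$ in each variable, with the
following properties.
\begin{enumerate}[(a)]
\item $G_m\ge\delta_0$ on $\T^2$, and $\int_\T G_m(z,w)\,d\nu(w)=1$.
\item If $\K_m$ is the operator with kernel $G_m$, then the non-zero terms of
$\Lambda$ are $1$, the non-zero eigenvalues of $\K_m^+$, and the non-zero terms of
$(\rho^m\mu_i)_{i\geq1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\rho\in[3/4,1)$ and $C$ with $|\lambda_i|\le C\rho^{3i}$, and order
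$\Lambda$ so that conjugate pairs are adjacent. Let $|\lambda_1|<\theta<1$. Then
$\sum_{i\ge1}|\lambda_i|^l<\theta^l$ for all but finitely many $l$. Using condition
(iv) for the remaining $l$, we find $\delta_0>0$ and $I$ such that
$1-3\delta_0>\theta$ and the non-zero terms of
$(1-3\delta_0,\lambda_1,\dots,\lambda_I)$ satisfy the hypotheses of
Theorem~\ref{thm:BH}. Increasing $I$, we may also assume that
$8\sum_{i>I}|\lambda_i|\le\delta_0$. Let $P$ be the resulting matrix. After
conjugation by a positive diagonal matrix, all its column sums equal $1-3\delta_0$.

Choose even continuous functions $\chi_j,\xi_i\ge0$ on $\T$, indexed like $P$, with
\[
 \sum_j\chi_j=1,\qquad\int_\T\xi_i\chi_j\,d\nu=\delta_{ij}.
\]
Approximate them uniformly by even real trigonometric polynomials, of degree at most
$m_0$, say. Both identities can be retained: the first by adjusting one $\chi_j$,
and the second by then applying a matrix close to the identity to the $\xi_i$. If
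the approximation is good enough, the kernel
\[
 G_{m_0}(z,w)=3\delta_0+\sum_{i,j}P_{ij}\,\xi_i(w)\chi_j(z)
\]
is at least $2\delta_0$, and it has mean $1$ in $w$. The double sum defines an
operator which has the same non-zero eigenvalues as $P$ and multiplies mean values
by $1-3\delta_0$. Hence the non-zero eigenvalues of $\K_{m_0}^+$ are the non-zero
numbers among $\lambda_1,\dots,\lambda_I$.

Divide $\lambda_{I+1},\lambda_{I+2},\dots$ into consecutive groups, each consisting
of a real number $x$ or a pair $x\pm iy$. To such a group assign the matrix
$\left(\begin{smallmatrix}x&0\\0&0\end{smallmatrix}\right)$ or
$\left(\begin{smallmatrix}x&-y\\y&x\end{smallmatrix}\right)$, respectively. Let
$m=m_0+2I'$, and let $(B_{jk})_{m_0<j,k\le m}$ be the block diagonal matrix formed
from the first $I'$ groups. Put
\[
 G_m(z,w)=G_{m_0}(z,w)+\tfrac12\sum_{j,k}B_{jk}(w^j+w^{-j})(z^k+z^{-k}).
\]
The added term is at most $8\sum_{i>I}|\lambda_i|\le\delta_0$ in modulus, and
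$\K_m^+=\K_{m_0}^+\oplus B$. The $i$-th unused term of $\Lambda$ has modulus at most
$C\rho^{3I'+3i}$, which is at most $\rho^{m+3i}$ for large $I'$. The unused terms,
divided by $\rho^m$, therefore form a target $\mu$.
\end{proof}

We can now state and prove the main theorem.

\begin{theorem}\label{thm:main}
For a complex sequence $\Lambda$ of non-increasing modulus, the following are
equivalent.
\begin{enumerate}[(a)]
\item $\Lambda$ is the eigenvalue sequence of an analytic expanding circle map.
\item $\Lambda$ is admissible.
\item For every integer $n$ with $|n|$ sufficiently large, $\Lambda$ is the
eigenvalue sequence of an analytic expanding circle map of degree $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
In view of Proposition~\ref{prop:nec}, we only need to show that (b) implies (c).

\emph{Step 1: choice of constants.}
Take $\rho$ and $\delta_0$ from Lemma~\ref{lem:head}, and $c,s,R$ as in
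Section~\ref{sec:model}. For $m$ and $\mu$ as in that lemma, let $b^+$ be the map
$b$ of Section~\ref{sec:rankone} for the target $\mu$, and $b^-$ the one for the
target $0$. By Proposition~\ref{prop:place}(c), we can fix $m$ so large that
\begin{equation}\label{eq:small}
 \frac{2c^{m+1}}{1-c}+2\sup_\T|b^+(M_\varphi)|+2\sup_\T|b^-(M_\varphi)|<\frac{\delta_0}2 .
\end{equation}
Take $\eps$ from Proposition~\ref{prop:stable}. Next, let $p$ be a Taylor polynomial
of $\varphi$ of such high degree that on $\cD$ we have $|p|<c$ and
$|p-\varphi|\le\eps/2$, the only zero of $p$ in $\cD$ is $0$, and \eqref{eq:small}
holds with $M_p$ in place of $M_\varphi$. The last requirement can be met by
Proposition~\ref{prop:place}(b). Then choose $r>0$ satisfying \eqref{eq:r} and
$4(m+1)r\le\delta_0/4$, and $J\ge1$ with $c^JR\le r$.

For $f\in QH^\infty_t$ with $t\le R$, and $t_1$ slightly larger than $t$, the
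sequence $M_pf$ is the image under $Q$ of the function
\[
 w\mapsto\int_{\T_{t_1}}\frac{p(z)}{w-p(z)}\,f(z)\,d\nu(z).
\]
So $M_p$ is bounded from $QH^\infty_t$ to $QH^\infty_{ct}$. As
$Y\subset H^\infty_R$, it follows that $M_p^J$ is bounded from $Y$ to $H^\infty_r$.
In particular, $b^\pm(M_p)\in H^\infty_r$ by Proposition~\ref{prop:place}(b).

\emph{Step 2: a family of maps.}
Let $\mathcal X$ be the set of families $\eta=(\eta_k^\pm)_{1\le k\le m+1}$ of real
sequences in $H^\infty_r$ with
\[
 \|\eta_k^\pm\|_{H^\infty_r}\le1\quad(k\le m),\qquad
 \|\eta_{m+1}^\pm-b^\pm(M_p)\|_{H^\infty_r}\le1 .
\]
This set is convex. By Montel's theorem it is compact for locally uniform
convergence on $\{|w|>r\}$, which on $\mathcal X$ is the same as convergence of each
coordinate. For $\eta\in\mathcal X$ define
\begin{align*}
 G(z,w)={}&G_m(z,w)+\sum_{j>m}\big(p(z)^jw^{-j}+p(1/z)^jw^j\big)\\
 &+\frac12\sum_{k=1}^{m+1}\Big((\iota_+\eta_k^+)(w)\,(z^{-k}+z^k)
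   -(\iota_-\eta_k^-)(w)\,(z^{-k}-z^k)\Big).
\end{align*}
This kernel is real on $\T^2$ and has the form \eqref{eq:G}, with $g$ bounded
uniformly in $\eta$. By the Schwarz lemma, elements of the unit ball of $H^\infty_r$
are at most $r$ in modulus on $\T$. The choices in Step~1 therefore give
$G\ge\delta_0/4$ on $\T^2$.

For large $n$, Section~\ref{sec:kernels} thus provides an expanding map $\tau$ of
degree $n$ for every $\eta\in\mathcal X$, and the estimates of
Proposition~\ref{prop:error} are uniform in $\eta$. By construction,
\begin{equation}\label{eq:K}
 \K^\pm=\K_m^\pm+M_pQ+\sum_{k=1}^{m+1}\eta_k^\pm\otimes e_k^*,
\end{equation}
where $\K_m^-=0$ and $\K_m^+$ involves only the first $m$ coordinates. By
Proposition~\ref{prop:error}(b), the operators
\[
 M^\pm(\eta)=M_p+Q(\tr^\pm-\K^\pm)|_Y
\]
belong to $\M_\eps$ for large $n$.

\emph{Step 3: a fixed point.}
Define $\mathcal F(\eta)=\tilde\eta$ by
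\[
 \tilde\eta_k^\pm=-(\tr^\pm-\K^\pm)e_k\quad(k\le m),\qquad
 \tilde\eta_{m+1}^\pm=b^\pm(M^\pm(\eta)).
\]
We claim that $\mathcal F$ maps $\mathcal X$ into itself when $n$ is large. By
Proposition~\ref{prop:error}(a) we have
$\|\tilde\eta_k^\pm\|_{H^\infty_r}=O(R^n)$ for $k\le m$. The same estimate with
$t=R$, and along the radii $t=\max(r,c^iR)$ for $0\le i<J$, gives
\[
 \|M^\pm(\eta)-M_p\|_{Y\to Y}=O(R^n),\qquad
 \|M^\pm(\eta)^J-M_p^J\|_{Y\to H^\infty_r}=O(R^n).
\]
Proposition~\ref{prop:place}(b) now shows that
\[
 \tilde\eta^\pm_{m+1}=M^\pm(\eta)^J\,b_J^\pm(M^\pm(\eta))
 \longrightarrow M_p^J\,b_J^\pm(M_p)=b^\pm(M_p)
\]
in $H^\infty_r$ as $n\to\infty$, uniformly in $\eta$. This proves the claim.

Fix any sufficiently large $n$. By Propositions~\ref{prop:error}(c)
and~\ref{prop:place}(b), each coordinate of $\mathcal F(\eta)$ depends continuously
on $\eta$. The Schauder--Tychonoff theorem yields $\eta\in\mathcal X$ with
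$\mathcal F(\eta)=\eta$.

\emph{Step 4: the spectrum.}
For this $\eta$, equation \eqref{eq:K} gives $\tr^\pm e_k=\K_m^\pm e_k$ for
$k\le m$. So the span of $e_1,\dots,e_m$ is invariant under $\tr^\pm$, and the
operator induced on the quotient is
\[
 Q\tr^\pm|_Y=M^\pm(\eta)+b^\pm(M^\pm(\eta))\otimes e_{m+1}^* .
\]
By Proposition~\ref{prop:place}(a), the operator $\tr^-$ has no non-zero
eigenvalues, while those of $\tr^+$ are the non-zero eigenvalues of $\K_m^+$
together with the non-zero numbers $\rho^m\mu_i$. By Lemma~\ref{lem:head}(b), the
eigenvalue sequence of $\tau$ is $\Lambda$.

Finally, $z\mapsto\tau(1/z)$ is an analytic expanding map of degree $-n$. Its
transfer operator acts as $\tr$ on even functions and as $-\tr$ on odd functions, so
its eigenvalue sequence is $\Lambda$ as well.
\end{proof}

We close with three examples.

\begin{example}
For every $\lambda\in(-1,1)$, the sequence $(1,\lambda,0,0,\dots)$ is admissible.
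Hence there is an analytic expanding circle map with $\sigma(\tr)=\{0,1,\lambda\}$.
In the same way, any finite list of numbers in $(0,1)$, with arbitrary
multiplicities, is the set of eigenvalues other than $0$ and $1$ of some map.
\end{example}

\begin{example}
The Blaschke sequence \eqref{eq:blaschke} has power sums
$(1-|\lambda|^{2l})/|1-\lambda^l|^2$, in agreement with Theorem~\ref{thm:main}. Its
geometric decay is not forced by analyticity. For instance, $\lambda_i=e^{-i^2}$ is
admissible, as is any positive sequence starting with $1>\lambda_1$ which decreases
faster. The lower bounds of \cite{BN} can therefore fail for maps with infinite
spectrum.
\end{example}

\begin{example}\label{ex:degree}
The degree in Theorem~\ref{thm:main}(c) must depend on $\Lambda$. For $0<t^2<1/2$,
the sequence $(1,it,-it,0,\dots)$ is admissible, and its first two power sums are
$1$ and $1-2t^2$. Suppose that it belongs to a map $\tau$ of degree $n$, and put
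$x_z=1/|1-\tau'(z)|$ for each of the $|n-1|$ fixed points $z$. By \eqref{eq:trace}
we have $\sum_zx_z=1$ and
\[
 1-2t^2\ge\sum_z\frac1{|1-\tau'(z)^2|}\ge\sum_z\frac{x_z^2}{1+2x_z}\ge\frac1{3|n-1|}.
\]
So $|n|\to\infty$ as $t^2\to1/2$. Which admissible sequences occur in a given degree
is not decided here.
\end{example}

\end{document}
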